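\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\al}{\alpha}
\newcommand{\va}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}

\begin{document}

\title{\textbf{Classification of solutions of the fractional Yamabe equation on the circle with finitely many singularities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the positive solutions of $(-\Delta)^\sigma u=u^{\frac{1+2\sigma}{1-2\sigma}}$ in dimension one, $0<\sigma<1/2$, with any finite number of singular points. On the circle, the solutions with at most $N$ singular points correspond bijectively, through their Fourier coefficients, to the positive definite Toeplitz matrices of size $N+1$ with unit diagonal. They are the extremals of a convex moment problem, and together with $0$ they form a sphere of dimension $2N$. Earlier classification theorems allow at most two singular points.
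\end{abstract}

\section{Introduction}

This paper is about the positive solutions of the conformally invariant equation
\begin{equation}\label{eq:n}
(-\Delta)^\sigma u=u^{\frac{n+2\sigma}{n-2\sigma}}\quad\mbox{in }\R^n\setminus\Lambda,
\end{equation}
where $\Lambda$ is a finite set and $\infty$ is counted as a possible singular point. They describe the conformal metrics of constant positive fractional curvature on a punctured sphere. We classify all of them when $n=1$, for every $\sigma\in(0,1/2)$.

Solutions with at most one singular point are the standard bubbles \cite{CGS,CLO,Li}. For two singular points and $\sigma=1$, the classification is due to Caffarelli, Gidas and Spruck \cite{CGS}. For $0<\sigma<1$ and $n\ge2$, Caffarelli, Jin, Sire and Xiong \cite{CJSX} obtained the blow up rate and radial symmetry, and pointed to the lack of an ODE analysis as the obstacle to going further. Periodic (Fowler) solutions were constructed in \cite{DPGW}. The two point problem was recently solved by Jin, Liao and Xiong \cite{JLX1,JLX2} for $0<\sigma<1$ and $n\geq2$, by K\"onig \cite{K} for integer $\sigma$, and by Andrade, DelaTorre, K\"onig, Ratzkin, Wei and Yang \cite{A} in the remaining cases, which include $n=1$.

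With three or more singular points there is no dilation invariance, and much less is known. Solutions were constructed by Schoen \cite{S} and Mazzeo and Pacard \cite{MP} for $\sigma=1$, and by Ao, DelaTorre, Gonz\'alez and Wei \cite{ADGW} for fractional orders. Mazzeo, Pollack and Uhlenbeck \cite{MPU} described the local structure of the moduli space for $\sigma=1$. To our knowledge, the literature contains no classification with three or more singular points for any $n>2\sigma$. The nearest result of this kind concerns a different equation: it is the classification of coplanar constant mean curvature surfaces of genus zero by Gro{\ss}e-Brauckmann, Kusner and Sullivan \cite{GKS}.

From now on $n=1$, and
\[
0<\sigma<\tfrac12,\qquad \al=1-2\sigma,\qquad p=\frac{1+2\sigma}{1-2\sigma}=\frac{2-\al}{\al}.
\]
Let $\T\subset\mathbb C$ be the unit circle, with normalized measure $\mathrm dx$. After stereographic projection and multiplication by a constant, \eqref{eq:n} becomes
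\begin{equation}\label{eq:main}
Pu=u^p\quad\mbox{on }\T\setminus\Lambda,
\end{equation}
where $Px^j=(\lambda_j/\lambda_0)x^j$ and $\lambda_j=\Gamma(|j|+\frac12+\sigma)/\Gamma(|j|+\frac12-\sigma)$. By a \emph{solution} we mean a nonnegative $u\in L^1(\T)$, $u\not\equiv0$, which outside some finite set is locally bounded and satisfies \eqref{eq:main} in the sense of distributions. Its singular set $\Lambda(u)$ consists of the points near which it is unbounded. Let $\cS_N$ be the set of solutions with at most $N$ singular points, with the $L^1$ topology.

Every solution belongs to $L^p$ (Lemma \ref{lem:int}), so we may define
\[
c_j(u)=\frac{\int_\T x^{-j}u^p\ud x}{\int_\T u^p\ud x}.
\]
Let $\cD_N$ be the set of $(c_1,\dots,c_N)\in\mathbb C^N$ for which the matrix $(c_{i-j})_{i,j=0}^N$ is positive definite, where $c_0=1$ and $c_{-j}=\overline{c_j}$. It is bounded, open and convex. Our main result is the following.

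\begin{thm}\label{thm:a}
For every $N\ge1$, the map $u\mapsto(c_1(u),\dots,c_N(u))$ is a homeomorphism of $\cS_N$ onto $\cD_N$.
\end{thm}

Thus $N$ complex numbers determine the solution, including its singular set, and positive definiteness is the only constraint on them. No symmetry, smallness or nondegeneracy is assumed. For example, when $k\ge2$, the solutions with exactly $k$ singular points which are invariant under rotation by $2\pi/k$ are precisely those with $c_1=\dots=c_{k-1}=0$ in $\cS_k$ and $0<|c_k|<1$.

Theorem \ref{thm:a} also determines the space $\cM_k$ of solutions with exactly $k$ singular points.

\begin{thm}\label{thm:b}
For $k\ge2$, the space $\cM_k$ is homeomorphic to $\T\times\R^{2k-1}$. The map $u\mapsto\Lambda(u)$ is continuous on $\cM_k$, and every set of $k$ points is in its range.
\end{thm}

Both theorems come from a variational characterization. A \emph{supersolution} is a nonnegative $v\in L^p(\T)$ with $Pv\ge v^p$ on $\T$. We identify it with the measure $m=Pv$. Supersolutions form a convex set $\cC$. Put
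\[
\Phi_N(m)=\Big(\int_\T x^{-j}\ud m\Big)_{j=0}^N\in\R\times\mathbb C^N,\qquad \cK_N=\Phi_N(\cC).
\]

\begin{thm}\label{thm:c}
Let $N\ge2$. Then $\cK_N$ is compact and convex, with nonempty interior. The map $\Phi_N$ sends $\cS_N\cup\{0\}$ homeomorphically onto $\partial\cK_N$, and it sends every other supersolution to the interior of $\cK_N$.
\end{thm}

This is a nonlinear form of the Carath\'eodory--Toeplitz theorem, in which the boundary of the moment cone corresponds to the measures with at most $N$ atoms; see \cite{KS,Si}. In that theorem, the atoms lie at the zeros of a nonnegative trigonometric polynomial $\tau$ of degree at most $N$. Here $\tau$ is replaced by a nonnegative solution $\phi$ of
\[
P\phi-pu^{p-1}\phi=P\tau,
\]
and the main difficulty is to show that $\phi$ still has at most $N$ zeros. We use two ingredients. The first is the method of moving spheres \cite{LZ,Li}, used as in \cite{CJSX}, which gives a maximum principle on each arc free of singularities. The second is an interpolation inequality for the Riesz kernel, which controls the interaction between different arcs. This inequality is the main new step. Alternating sums of point masses are also used as test functions in \cite{K,A}, and bounds of a similar type occur in extremal problems for convex conformal maps \cite{BPW}. We need no gluing construction and no information on Fowler solutions.

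The proof uses the cyclic order of $\T$, and we make no claim for $n\ge2$. We also leave open whether the solutions with a \emph{fixed} singular set always form a manifold.

Section \ref{sec:pre} collects notation and standard facts. The two ingredients above are proved in Sections \ref{sec:ms} and \ref{sec:int}. In Section \ref{sec:ext} we show that singular solutions are extremal, and in Section \ref{sec:reg} we prove the converse. The three theorems are deduced in Section \ref{sec:class}.

\section{Preliminaries}\label{sec:pre}

Distances on $\T$ are chordal. An \emph{arc} is an open arc with two distinct endpoints. We write $T_N$ for the real trigonometric polynomials of degree at most $N$. We use the standard formulas
\[
P\psi(x)=\psi(x)+c\int_\T\frac{\psi(x)-\psi(y)}{|x-y|^{1+2\sigma}}\ud y,\qquad
P^{-1}m(x)=Gm(x):=\int_\T G(x,y)\ud m(y),
\]
where $G(x,y)=c'|x-y|^{-\al}$, the constants $c,c'$ are positive, and $G1=1$.

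A M\"obius map $g$ of $\T$, of either orientation, satisfies $|gx-gy|^2=|g'(x)||g'(y)||x-y|^2$. It acts on functions by $v_g=|g'|^{\al/2}v\circ g$, and on measures by $\int v_g\ud m_g=\int v\ud m$. Then
\[
G(m_g)=(Gm)_g,\qquad (v^p\ud x)_g=(v_g)^p\ud x.
\]
We let $\cT_N$ be the set of all $\tau_g$ with $\tau\in T_N$ and $g$ M\"obius.

For an arc $I$, let $R_I$ be the inversion in the circle or line orthogonal to $\T$ through $\partial I$. If $I$ is shorter than a half circle, then $|R_I'|>1$ on $I$. We write $v^I$ and $m^I$ for the action of $R_I$, and set
\[
G^I(x,y)=|R_I'(x)|^{\al/2}G(R_Ix,y),\qquad G_I=G-G^I,\qquad G_I\nu(x)=\int_IG_I(x,y)\ud\nu(y).
\]
For $q\in\T\setminus\partial I$, let $S:\T\to\R\cup\{\infty\}$ be a M\"obius map with $Sq=\infty$ and $S(\partial I)=\{\pm1\}$. It conjugates $R_I$ to $\xi\mapsto1/\xi$. Hence, for some $\kappa>0$,
\begin{equation}\label{eq:S}
\begin{aligned}
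|Sx-Sy|^{-\al}&=\kappa|x-q|^\al|y-q|^\al G(x,y),\\
|1-Sx\,Sy|^{-\al}&=\kappa|x-q|^\al|y-q|^\al G^I(x,y).
\end{aligned}
\end{equation}
In particular, $G_I$ is symmetric and positive on $I\times I$. If $v=Gm$ is finite on $I$, then splitting the integral over $I$ and $R_II$ gives
\begin{equation}\label{eq:refl}
v^I-v=G_I(m^I-m)\quad\mbox{on }I.
\end{equation}

\begin{lem}\label{lem:int}
Every solution belongs to $L^p(\T)$ and satisfies $u=G(u^p)$. In particular, it is positive, and continuous outside $\Lambda(u)$.
\end{lem}

\begin{proof}
This is the usual cut-off argument. Let $d$ be the distance to the exceptional finite set. Let $\chi_\va$ be a standard cut-off function, equal to $1$ for $d\le\va$ and to $0$ for $d\ge2\va$. For smooth $\psi$ we have $|P(\psi\chi_\va)|\le C\va(\va+d)^{-1-2\sigma}$. Since $1/p'=4\sigma/(1+2\sigma)>2\sigma$, it follows that
\begin{equation}\label{eq:cut}
\|P(\psi\chi_\va)\|_{L^{p'}}\le C\va^{1/p'-2\sigma}\to0.
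\end{equation}
Let $\zeta=1-\chi_\va$ and let $l\ge p'$ be an integer. Convexity gives $P(\zeta^l)\le l\zeta^{l-1}P\zeta$, and therefore $\int u^p\zeta^l\le C(\int u^p\zeta^l)^{1/p}$. Thus $u\in L^p$. Testing with $\psi(1-\chi_\va)$ and using \eqref{eq:cut}, we obtain $Pu=u^p$ on $\T$.
\end{proof}

By \cite{CLO} and \cite[Theorem 1.1]{Li}, every positive continuous solution of $w=|\cdot|^{-\al}*w^p$ on $\R$ is a multiple of $(\lambda^2+|\xi-\xi_0|^2)^{-\al/2}$ for some $\lambda>0$ and $\xi_0\in\R$. Consequently $\cS_1$ consists of the bubbles
\[
u_z(x)=\Big(\frac{1-|z|^2}{|x-z|^2}\Big)^{\al/2},\qquad |z|<1,
\]
which are the M\"obius images of $u\equiv1$.

Next is a variant of the classical unique continuation property of Riesz potentials.

\begin{lem}\label{lem:uc}
Let $\nu$ be a finite signed measure which vanishes on an arc $J$, and let $\tau\in\cT_N$. If $G\nu+\tau=0$ on $J$, then $\nu=0$ and $\tau=0$.
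\end{lem}

\begin{proof}
We may assume $\tau\in T_N$. Stereographic projection from a point of $J$ gives
\[
\int(\xi-\eta)^{-\al}\ud\tilde\nu(\eta)=Q(\xi)(1+\xi^2)^{-N-\al/2}\quad\mbox{for large }\xi>0.
\]
Here $Q$ is a polynomial, and $\tilde\nu$ is the compactly supported image of $\nu$, multiplied by a positive weight. The left side continues holomorphically to the upper half plane. The right side has a branch point at $i$ unless $Q=0$. So $\tau=0$, and the expansion at infinity shows that all moments of $\tilde\nu$ vanish.
\end{proof}

Finally, we introduce a regularization. For $0\le\delta\le1/2$ and $s\ge0$, let
\[
f_\delta(s)=s^p(1+\delta s)^{1-p}.
\]
This function is increasing and strictly convex in $s$, and $f_\delta'$ is bounded if $\delta>0$. Let $\cC_\delta$ be the convex set of finite nonnegative measures with $m\ge f_\delta(Gm)\ud x$. Then $\cC=\cC_0\subset\cC_\delta$. By Jensen's inequality, $\cC_\delta$ is preserved by mollification, and $m(\T)\ge f_\delta(m(\T))$. Therefore
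\begin{equation}\label{eq:mass}
\int_\T Gm\ud x=m(\T)\le(1-\delta)^{-1}\le2.
\end{equation}
Weak convergence of measures implies $L^1$ convergence of their potentials. By Fatou's lemma $\cC_\delta$ is weakly compact. On it, the weak topology agrees with the $L^1$ topology of the potentials.

\section{A maximum principle on regular arcs}\label{sec:ms}

In this section $0\ne m\in\cC_\delta$, $v=Gm$ and $f=f_\delta$. We let $I$ be an arc on which $v$ is locally bounded and $m=f(v)\ud x$. We assume one of the following:
\begin{itemize}
\item[(a)] $\delta>0$ and $I$ is shorter than a half circle;
\item[(b)] $\delta=0$ and $v$ is unbounded on $\T$.
\end{itemize}

\begin{prop}\label{prop:ms}
Let $J\subset I$ be an arc, with $\overline J\subset I$ in case {\rm(b)}. Then
\[
v^J-v>0\quad\mbox{and}\quad v^J-v\ge G_J\big(f(v^J)-f(v)\big)\quad\mbox{on }J.
\]
\end{prop}

\begin{proof}
With $\lambda=|R_J'|^{\al/2}$ we have $m^J\ge f_{\delta/\lambda}(v^J)\ud x$. Hence
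\begin{equation}\label{eq:src}
m^J-m\ge\big(f(v^J)-f(v)\big)\ud x\quad\mbox{on }J,
\end{equation}
and the inequality is strict in case (a), where $\lambda>1$. Together with \eqref{eq:refl}, this gives the second assertion.

We next observe that $v^J\ge v$ on $J$ implies $v^J>v$ on $J$. Indeed, $m^J-m$ is then nonnegative on $J$, so by \eqref{eq:refl} it suffices to see that it is not zero there. In case (a) this follows from strictness in \eqref{eq:src}. In case (b), its vanishing would give $v^J=v$ on $J$, and $v$ would be bounded.

Suppose that $\overline J\subset I$. Let $J_t$, $0<t\le1$, be concentric arcs growing from a point to $J$, and let $w_t=v^{J_t}-v$. As $v$ is bounded on $J$, the negative part of $w_t$ is bounded on $J_t$, and
\[
w_t^-\le C\,G(w_t^-1_{J_t})\quad\mbox{on }J_t,
\]
with $C$ independent of $t$. Taking suprema, we find $\eta>0$ such that $w_t\ge0$ on $J_t$ whenever $|J_t\cap\{w_t<0\}|<\eta$. Consider the set of $t$ for which $w_t\ge0$ on $J_t$. It contains all small $t$. It is closed, because $t\mapsto w_t$ is continuous in $L^1$. It is open, by the same continuity, the observation above and the choice of $\eta$. So it contains $t=1$. In case (a), a general $J$ is treated by approximation and the same observation.
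\end{proof}

\begin{lem}\label{lem:har}
Let $x\in I$ and $d=\mathrm{dist}(x,\partial I)$. Then $v(x)\le\frac32v(y)$ whenever $|x-y|\le d/8$. Moreover, $v(x)\le C/d$, and in case {\rm(b)}
\begin{equation}\label{eq:up}
v(x)\le Cd^{-\al/2}.
\end{equation}
The constant $C$ depends only on $\sigma$.
\end{lem}

\begin{proof}
Let $y\ne x$. Take $A$ with $|A-x|=d/4$ on the side of $x$ opposite to $y$. There is an arc $J\ni x$, from $A$ to a point between $x$ and $y$, with $R_Jx=y$. Since
\[
|R_J'(x)|=|y-A|^2/|x-A|^2\le9/4,
\]
Proposition \ref{prop:ms} gives the first claim. The second follows from \eqref{eq:mass}. In case (b) we also get $v(x)\ge G(v^p)(x)\ge C^{-1}d^{1-\al}v(x)^p$, which is \eqref{eq:up}.
\end{proof}

Let $W\ge0$ be a bounded function. We say that an arc $I$ is \emph{$W$-stable} if the only bounded $\phi$ with $0\le\phi\le G_I(W\phi)$ on $I$ is $\phi=0$.

\begin{lem}\label{lem:mp}
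Suppose that $W\le f'(v)$ on $I$ in case {\rm(a)}, and that $W<f'(v)$ on $I$ in case {\rm(b)}. Then $I$ is $W$-stable.
\end{lem}

\begin{proof}
Let $\phi$ be as in the definition, and let $\nu=W\phi$. For $J$ as in Proposition \ref{prop:ms}, put $w=v^J-v$ and $h=f(v^J)-f(v)$. Then $G_Jh\le w$ and $h>f'(v)w>0$ a.e. The inequality
\[
2\nu(x)\nu(y)\le\nu(x)^2\frac{h(y)}{h(x)}+\nu(y)^2\frac{h(x)}{h(y)}
\]
gives $\int_J\nu\,G_J\nu\le\int_J\nu^2w/h$. In case (a), take $J=I$. In case (b), use $w/h\le1/f'(v)$ and let $J$ increase to $I$, using Fatou's lemma. If $\nu$ is not zero a.e., both cases give
\[
\int_I\nu\,G_I\nu<\int_{I\cap\{\nu>0\}}\frac{\nu^2}{W}=\int_I\nu\phi .
\]
This contradicts $\phi\le G_I\nu$. So $\nu=0$ a.e., and then $\phi=0$.
\end{proof}

\section{An interpolation inequality for the Riesz kernel}\label{sec:int}

We begin on the real line. Square brackets denote divided differences.

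\begin{lem}\label{lem:line}
Let $Z\subset\R$ be a finite set containing $\pm1$. Suppose that either
\begin{itemize}
\item[\rm(i)] $Z\cap(-1,1)=\emptyset$ and $|\xi|,|\eta|<1$, or
\item[\rm(ii)] $Z\subset[-1,1]$, $\#Z$ is odd, and $|\xi|,|\eta|>1$.
\end{itemize}
Then the Lagrange polynomial $\Pi_Z$ interpolating $\psi(\zeta)=|\zeta-\eta|^{-\al}$ on $Z$ satisfies
\[
\Pi_Z(\xi)\ge|1-\xi\eta|^{-\al}.
\]
\end{lem}

\begin{proof}
In case (ii) we may assume $\eta>1$, so that all derivatives of $\psi$ are positive on $(-\infty,\eta)$. If $\xi>1$, Newton's formula starting at the node $1$ gives $\Pi_Z(\xi)\ge(\eta-1)^{-\al}\ge(\xi\eta-1)^{-\al}$. If $\xi<-1$, the interpolation error $\psi[Z,\xi]\prod_{z\in Z}(\xi-z)$ is negative. Hence $\Pi_Z(\xi)\ge(\eta+|\xi|)^{-\al}\ge(1+|\xi|\eta)^{-\al}$.

We prove case (i) in two steps.

\medskip
\emph{Step 1: reductions.} If $Z$ contains points $z<-1$ and $z'>1$, Neville's formula
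\[
\Pi_Z(\xi)=\frac{z'-\xi}{z'-z}\,\Pi_{Z\setminus\{z'\}}(\xi)+\frac{\xi-z}{z'-z}\,\Pi_{Z\setminus\{z\}}(\xi)
\]
is a convex combination. By induction and symmetry, we may assume that $Z=\{\pm1\}\cup Z_0$ with $Z_0\subset(-\infty,-1)$. Next,
\[
r^{-\al}=\frac{\sin\pi\al}{\pi}\int_0^\infty\frac{s^{-\al}}{r+s}\ud s\quad\mbox{for }r>0.
\]
So it suffices to show, for each $s>0$, that the polynomial $\Pi$ interpolating $(|\zeta-\eta|+s)^{-1}$ on $Z$ satisfies $\Pi(\xi)\ge1/b$, where $b=1-\xi\eta+s$.

\medskip
\emph{Step 2: an explicit formula.} Put
\[
t=\eta+s,\qquad a=1-\eta+s,\qquad h(\zeta)=\prod_{z\in Z_0}\frac1{\zeta-z},\qquad g(\zeta)=\frac{h(\zeta)}{1+\zeta}.
\]
On $(-1,\infty)$ we have $h>0$, $h'\le0$, $h''\ge0$ and $h'''\le0$. The data are $1/(t-\zeta)$ at the zeros of the polynomial $1/g$, and $1/a$ at $\zeta=1$. Hence
\[
\Pi(\zeta)=\frac{1-g(t)/g(\zeta)}{t-\zeta}+\frac{\mathrm{const}}{g(\zeta)},
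\qquad\mbox{and so}\qquad
g(\xi)\Pi(\xi)=\frac{g(1)}a+g[1,t]-g[\xi,t].
\]
We have $h[\zeta,t]=(1+t)g[\zeta,t]+g(\zeta)$, $1+t-a=2\eta$ and $1+t-b=\eta(1+\xi)$. It follows that
\begin{equation}\label{eq:key}
(1+t)g(\xi)\Big(\Pi(\xi)-\frac1b\Big)=(1-\xi)\,h[\xi,1,t]+\eta\Big(\frac{h(1)}a-\frac{h(\xi)}b\Big).
\end{equation}
If $\eta\le0$, then $b\le a$, and both terms on the right are nonnegative.

If $\eta>0$, let $t^*=(1+s)/\eta$. Then $t^*>\max(1,t)$, $a=\eta(t^*-1)$ and $b=\eta(t^*-\xi)$. Since $h'''\le0$,
\[
(1-\xi)\,h[\xi,1,t]\ge(1-\xi)\,h[\xi,1,t^*]=\frac{h(t^*)-h(1)}{t^*-1}-\frac{h(t^*)-h(\xi)}{t^*-\xi}.
\]
Thus the right side of \eqref{eq:key} is at least $h(t^*)\big(\frac1{t^*-1}-\frac1{t^*-\xi}\big)>0$.
\end{proof}

We pass to the circle by averaging over the point sent to infinity.

\begin{prop}\label{prop:key}
Let $k\ge2$, and let $X$ consist of distinct points $A_1,x_1,\dots,A_k,x_k$ in cyclic order. Let $I_r\ni x_r$ be the components of $\T\setminus\{A_1,\dots,A_k\}$. For $z\in X$ put
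\[
\beta(z)=\prod_{z'\in X\setminus\{z\}}|z-z'|^{-1}.
\]
If $\phi=G\nu+\tau$, where $0\le\nu\in L^\infty(\T)$ and $\tau\in T_{k-1}$, then
\begin{equation}\label{eq:ineq}
\sum_{r=1}^k\beta(x_r)\big(\phi-G_{I_r}\nu\big)(x_r)\le\sum_{r=1}^k\beta(A_r)\phi(A_r).
\end{equation}
\end{prop}

\begin{proof}
Let $\gamma(x_r)=\beta(x_r)$ and $\gamma(A_r)=-\beta(A_r)$. Fix $r$ and $q\notin X$, and let $S$ be as in \eqref{eq:S} for $I=I_r$. By \eqref{eq:S}, the product $\prod_{z'\ne z}|Sz-Sz'|^{-1}$ equals $\beta(z)|z-q|^{2k-2}$, up to a factor independent of $z$. The coefficients of a divided difference alternate in sign, and $\#X$ is even. Therefore
\begin{equation}\label{eq:dd}
\sum_{z\in X}\gamma(z)|z-q|^{2k-2}Q(Sz)=0\quad\mbox{for all polynomials $Q$ of degree at most }2k-2.
\end{equation}
All Fourier coefficients of $|\cdot-q|^{2k-2}$ up to order $k-1$ are nonzero, so these functions span $T_{k-1}$ as $q$ varies. Taking $Q=1$, we get $\sum\gamma(z)\tau(z)=0$.

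Now let $y\in I_r\setminus\{x_r,q\}$, and let $Q$ interpolate $|\cdot-Sy|^{-\al}$ on $S(X\setminus\{x_r\})$. Apply Lemma \ref{lem:line}, in case (i) if $q\notin I_r$ and in case (ii) if $q\in I_r$. It gives $Q(Sx_r)\ge|1-Sx_r\,Sy|^{-\al}$. By \eqref{eq:dd} and \eqref{eq:S},
\[
\sum_{z\ne x_r}\gamma(z)|z-q|^{2k-2+\al}G(z,y)+\beta(x_r)|x_r-q|^{2k-2+\al}G^{I_r}(x_r,y)\le0.
\]
The integral of $|z-q|^{2k-2+\al}$ over $q\in\T$ does not depend on $z$. Integrating in $q$, we obtain
\[
\sum_{z\in X}\gamma(z)G(z,y)\le\beta(x_r)G_{I_r}(x_r,y)\quad\mbox{for }y\in I_r\setminus\{x_r\}.
\]
Multiplying by $\nu(y)$, integrating and summing over $r$ gives \eqref{eq:ineq}.
\end{proof}

\begin{cor}\label{cor:zeros}
Let $N\geq1$, let $W,\phi\ge0$ be bounded, and let $\phi=G(W\phi)+\tau$ with $\tau\in\cT_N$. Suppose that $\phi$ vanishes on a finite set $F$ with $\#F>N$, and that every component of $\T\setminus F$ is $W$-stable. Then $\phi\equiv0$.
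\end{cor}

\begin{proof}
The statement is M\"obius covariant, with $W$ replaced by $|g'|^{1-\al}W\circ g$. So let $\tau\in T_N$. On each component $I_r$, either $\phi$ vanishes identically, or $\phi>G_{I_r}(W\phi)$ at some point. If $\phi\not\equiv0$, we can therefore choose the $x_r$ so that all terms on the left of \eqref{eq:ineq} are nonnegative and one is positive. The right side is zero, a contradiction.
\end{proof}

\section{Singular solutions are extremal}\label{sec:ext}

\begin{prop}\label{prop:ext}
Let $u\in\cM_k$, $k\ge2$. There is a nonzero $\tau\in T_k$ such that $u^p\ud x$ minimizes $\int\tau\ud m$ over $m\in\cC$.
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda(u)$ and $d=\mathrm{dist}(\cdot,\Lambda)$. Let $\omega(x)=\prod_{A\in\Lambda}|x-A|^2\in T_k$. For small $\va>0$ put
\[
W=(1-\va)pu^{p-1}1_{\{d\ge\va\}}.
\]
By Lemma \ref{lem:mp}, every arc disjoint from $\Lambda$ is $tW$-stable for $0\le t\le1$.

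\medskip
\emph{Step 1.} We construct $\phi\ge0$, $\phi\not\equiv0$, such that $\phi=0$ on $\Lambda$ and $\phi-G(W\phi)\in T_k$.

The map which assigns to an element of $T_k$ its values and first derivatives on $\Lambda$ has kernel $\R\omega$. It is therefore onto $\R^{2k}$. Fix a linear operator $H$, with values in $T_k$, such that $\psi-H\psi$ and its derivative vanish on $\Lambda$. For $h\in C(\T)$ define
\[
Kh=\frac{G(W\omega h)-HG(W\omega h)}{\omega}.
\]
The function $G(W\omega h)$ is H\"older continuous on $\T$ and smooth near $\Lambda$, with bounds in terms of $\|h\|_\infty$. So $K$ is compact on $C(\T)$. Let $E_t$ be the kernel of
\[
\mathrm{Id}-tK:C(\T)\to C(\T)/\R,
\]
which is a Fredholm operator of index one. If $h\in E_t$, then $\phi=\omega h$ satisfies $\phi-G(tW\phi)\in T_k$.

\medskip
\emph{Claim.} If $0\le t\le1$, $h\in E_t$, $h\ge0$ and $h\not\equiv0$, then $h>0$ on $\T$.

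\medskip
A zero of $h$ outside $\Lambda$ is excluded by Corollary \ref{cor:zeros}. Suppose that $h(A)=0$ for some $A\in\Lambda$, and let $\nu=tW\phi$. Choose a point $x_r$ in each component $I_r$ of $\T\setminus\Lambda$ so that $(\phi-G_{I_r}\nu)(x_r)\ge0$, with strict inequality for some $r$.

We apply Proposition \ref{prop:key} with $k+1$ arcs. Their endpoints are the points of $\Lambda\setminus\{A\}$ and $Ae^{\pm i\theta}$, and their marked points are the $x_r$ and $A$. Let $\theta\to0^+$. The term of the marked point $A$ is zero, because $\phi(A)=0$ and $\nu=0$ near $A$. The weights $\beta(x_r)$ have positive limits. Hence, by dominated convergence, the left side of \eqref{eq:ineq} has a positive limit. On the right side, $\beta(Ae^{\pm i\theta})=O(\theta^{-2})$ and $\phi(Ae^{\pm i\theta})=o(\theta^2)$, so the limit is zero. This proves the claim.

Consider the set of $t\in[0,1]$ for which $E_t$ contains a positive function. It contains $0$. It is closed, by the compactness of $K$ and the claim. For $t$ in this set $\dim E_t=1$, since otherwise some nontrivial element of $E_t$ would be nonnegative and have a zero. The Fredholm operator is then onto, and its kernel varies continuously near $t$. So the set is also open, and it contains $1$. Step 1 follows.

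\medskip
\emph{Step 2.} We let $\va\to0$. Write $\nu=W\phi$ and $\phi=G\nu+\tau_\va$. Here $\tau_\va\ne0$, since otherwise $G\nu$ would vanish on $\Lambda$, forcing $\nu=0$ and $\phi=0$. Normalize $\|\tau_\va\|_\infty=1$. Evaluating at the points of $\Lambda$, we find
\begin{equation}\label{eq:nu}
\int_\T\nu\,d^{-\al}\ud x\le C,
\end{equation}
with $C$ independent of $\va$. Let $m\in\cC$ and $v=Gm$. Then
\begin{align*}
\int\tau_\va\ud m-\int\tau_\va u^p
&\ge\int\phi\big(v^p-u^p-W(v-u)\big)\\
&\ge-\int_{\{d<\va\}}\phi u^p-\frac{\va}{1-\va}\int\nu u,
\end{align*}
where we used $v^p-u^p\ge pu^{p-1}(v-u)$ on $\{d\ge\va\}$. The last term is $O(\va)$ by \eqref{eq:up} and \eqref{eq:nu}. By \eqref{eq:up} we also have $u^p\le Cd^{\al/2-1}$. Therefore
\[
\int_{\{d<\va\}}u^p\le C\va^{\al/2},\qquad G(u^p1_{\{d<\va\}})\le C\va^{\al/2}d^{-\al}\quad\mbox{on }\{d\ge\va\}.
\]
Since $\phi\le1+G\nu$, these bounds and \eqref{eq:nu} give $\int_{\{d<\va\}}\phi u^p\le C\va^{\al/2}$. Any limit point $\tau$ of $\tau_\va$ has the required property.
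\end{proof}

\section{Extremal supersolutions are solutions}\label{sec:reg}

Throughout this section $N\ge2$ and $0\ne\tau\in\cT_N$. We first study the regularized problem.

\begin{lem}\label{lem:mult}
Let $\delta>0$ and $f=f_\delta$. Let $m$ minimize $\int\tau\ud m$ over $\cC_\delta$, and let $v=Gm$. There is a continuous $\phi\ge0$ such that
\begin{equation}\label{eq:mult}
\phi=G(f'(v)\phi)+\tau,\qquad\int\phi\ud m=\int\phi f(v)\ud x.
\end{equation}
Outside $Z=\{\phi=0\}$, the function $v$ is locally bounded and $m=f(v)\ud x$. The set $Z$ either has at most $N$ points or lies in a closed half circle.
\end{lem}

\begin{proof}
Extend $f$ by zero to $(-\infty,0)$. It is then convex and $C^1$, with a Lipschitz constant $L$. Let $\mu$ be the minimum value. For $\rho\in L^\infty$ put $F(\rho)=f(G\rho)-\rho$. The map $F$ is convex, $F(1/2)$ is a negative constant, and $F(\rho)\le0$ implies $\int\tau\rho\ge\mu$. The Lagrange multiplier theorem for convex constraints (Hahn--Banach separation in $\R\times L^\infty$) gives a positive linear functional $\ell$ on $L^\infty$ with
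\begin{equation}\label{eq:lag}
\int\tau\rho+\ell(F(\rho))\ge\mu\quad\mbox{for all }\rho\in L^\infty.
\end{equation}
Apply this to large multiples of $\rho\ge0$. We get $\ell(\rho)\le C\int\rho+L\,\ell(G\rho)$. Some power of $G$ has a bounded kernel, so iteration gives $\ell(\rho)\le C'\int\rho$. Thus $\ell$ is integration against a nonnegative $\phi\in L^\infty$.

Let $\rho_j\to m$ be mollifications of $m$. Then $F(\rho_j)\le0$ and $\int\tau\rho_j\to\mu$. By \eqref{eq:lag}, $\int\phi F(\rho_j)\to0$. Taking $\rho=\rho_j+t\psi$ in \eqref{eq:lag} and letting $j\to\infty$, we obtain
\[
t\int(\tau-\phi)\psi+\int\phi\big(f(v+tG\psi)-f(v)\big)\ge0\quad\mbox{for all }t\in\R,\ \psi\in L^\infty.
\]
Differentiation at $t=0$ gives the first identity in \eqref{eq:mult}. In particular $\phi$ is continuous, and the second identity follows from $\int\phi F(\rho_j)\to0$.

Consequently $m=f(v)\ud x$ outside $Z$. For arcs $J'\Subset J\Subset\T\setminus Z$ we have $v\le L\,G(v1_J)+C$ on $J'$. Finitely many applications of Young's inequality on shrinking arcs show that $v$ is locally bounded outside $Z$.

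If $m=0$, then $\phi=\tau\ge0$ has at most $N$ zeros. Let $m\ne0$, and suppose that $Z$ has more than $N$ points and lies in no closed half circle. Put $W=f'(v)$. Every component of $\T\setminus Z$ is shorter than a half circle, and so is $W$-stable by Lemma \ref{lem:mp}. Since $W\le L$, all sufficiently short arcs are $W$-stable as well.

Cut $\T$ into closed arcs of such small length. Let $F$ contain the first and last point of $Z$ in each of them, and add points of $Z$ if necessary so that $N<\#F<\infty$. Each component of $\T\setminus F$ is either short or a component of $\T\setminus Z$. Corollary \ref{cor:zeros} gives $\phi\equiv0$, contrary to $\tau\ne0$.
\end{proof}

\begin{prop}\label{prop:reg}
The functional $\int\tau\ud m$ has exactly one minimizer in $\cC$, and it belongs to $\cS_N\cup\{0\}$.
\end{prop}

\begin{proof}
\emph{Step 1: passage to the limit.} Let $m_\delta,v_\delta,\phi_\delta,Z_\delta$ be as in Lemma \ref{lem:mult}. Along a sequence $\delta\to0$, we have $m_\delta\to m$ weakly and $v_\delta\to u=Gm$ in $L^1$ and a.e. We may also assume that $Z_\delta\to Z$ in the Hausdorff sense, allowing all these sets to be empty. By Fatou's lemma $m\in\cC$. Since $\cC\subset\cC_\delta$, it is a minimizer. By Lemma \ref{lem:har}, applied on short arcs, the $v_\delta$ are locally uniformly bounded outside $Z$.

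Let $\Lambda$ be the smallest closed set outside which $u$ is locally bounded and $m=u^p\ud x$. Then $\Lambda\subset Z$. Hence
\begin{equation}\label{eq:alt}
\Lambda\mbox{ has at most $N$ points or lies in a closed half circle.}
\end{equation}

\emph{Step 2: uniqueness.} Fix an arc $J\Subset\T\setminus Z$, and put $\nu_\delta=f_\delta'(v_\delta)\phi_\delta$. We claim that, along a subsequence, the $\phi_\delta$ have a common positive lower bound on some arc $J'\subset J$.

This is clear if $\int\nu_\delta$ is unbounded, since the kernel $G$ is bounded below. Otherwise we may assume that $\nu_\delta\ud x\to\nu$ weakly. Then $\phi_\delta\to\phi=G\nu+\tau$ in $L^1$. If $\phi$ is positive at some point of $J$, the claim follows on replacing the kernel $G$ by the continuous kernel $\min(G,M)$, with $M$ large. If not, then $\phi=0$ a.e.\ on $J$. Since $\nu_\delta\le C\phi_\delta$ on $J$, we get $\nu(J)=0$. Lemma \ref{lem:uc} then gives $\tau=0$, which is false. The claim follows.

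Let $\tilde m\in\cC$ be any minimizer, and let $\tilde u=G\tilde m$. By \eqref{eq:mult},
\begin{align*}
\int\tau\ud(\tilde m-m_\delta)={}&\int\phi_\delta\,\big(\mathrm d\tilde m-f_\delta(\tilde u)\ud x\big)\\
&+\int\phi_\delta\big(f_\delta(\tilde u)-f_\delta(v_\delta)-f_\delta'(v_\delta)(\tilde u-v_\delta)\big)\ud x.
\end{align*}
The left side tends to zero, and both integrands on the right are nonnegative. By Fatou's lemma and the strict convexity of $s^p$, we have $\tilde m=\tilde u^p\ud x$ and $\tilde u=u$ on $J'$. Thus $\tilde m-m$ and its potential both vanish on $J'$. Lemma \ref{lem:uc} gives $\tilde m=m$.

\medskip
\emph{Step 3: counting the singular points.} Suppose that $\Lambda$ has more than $N$ points, and hence at least three. Choose a M\"obius map $g$ such that $g^{-1}\Lambda$ contains the cube roots of unity. Since $\cC$ is M\"obius invariant, $m_g$ is a minimizer for $\tau_g\in\cT_N$. By Steps 1 and 2 applied to $\tau_g$, the set $g^{-1}\Lambda$ satisfies \eqref{eq:alt}. This is a contradiction.

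Thus $\#\Lambda\le N$. Finally, $m$ has no atoms, because $u\in L^p$ and $\al p>1$. Therefore $m=u^p\ud x$ on $\T$.
\end{proof}

\section{Classification}\label{sec:class}

We use two classical facts on the trigonometric moment problem; see \cite{Si}. First, $c\in\cD_N$ if and only if $(1,c)=\Phi_N(m)$ for a probability measure $m$ of infinite support, and $m$ can then be chosen with a smooth positive density. Second, for $(c_1,\dots,c_{N-1})\in\cD_{N-1}$, the admissible values of $c_N$ fill an open disc, whose center and radius vary continuously.

\begin{proof}[Proof of Theorem \ref{thm:c}]
The set $\cK_N$ is compact and convex because $\cC$ is. Let $c\in\cD_N$, and let $\rho$ be a smooth positive density with $\Phi_N(\rho\ud x)=(1,c)$. For small $t>0$ we have $t\rho>(G(t\rho))^p$ on $\T$. This persists if a small element of $T_N$ is added to $t\rho$. Hence
\begin{equation}\label{eq:ray}
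t(1,c)\in\mathrm{int}\,\cK_N\quad\mbox{for all small }t>0.
\end{equation}

Let $\cE_N$ be the compact set of $m\in\cC$ with $\Phi_N(m)\in\partial\cK_N$. By the supporting hyperplane theorem, it consists of the minimizers of the functionals $\int\tau\ud m$ with $0\ne\tau\in T_N$. By Proposition \ref{prop:reg}, $\cE_N\subset\cS_N\cup\{0\}$, and $\Phi_N:\cE_N\to\partial\cK_N$ is a bijection, hence a homeomorphism. By Proposition \ref{prop:ext}, $\cE_N$ contains $\cM_k$ for $2\le k\le N$. It contains $0$, by taking $\tau=1$. It also contains the solution $u\equiv1$, by \eqref{eq:mass} and taking $\tau=-1$.

It remains to show that every bubble belongs to $\cE_2\subset\cE_N$. The bubbles are mapped by $\Phi_2$ to a smooth image of a disc, while nonempty open subsets of $\partial\cK_2$ have dimension four. So $u\equiv1$ is a limit of elements of $\cM_2$. By M\"obius invariance, so is every bubble. Since $\cE_2$ is closed, the proof is complete.
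\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:a}]
Solutions are positive, so the map takes values in $\cD_N$. Let $N\ge2$. For $c\in\cD_N$, let $t(c)$ be the largest $t$ with $t(1,c)\in\cK_N$. By \eqref{eq:ray} and convexity, $t(1,c)$ is an interior point for $0<t<t(c)$. So $t(c)$ is lower semicontinuous. It is upper semicontinuous because $\cK_N$ is compact. Thus $c\mapsto t(c)(1,c)$ is a homeomorphism of $\cD_N$ onto $\partial\cK_N\setminus\{0\}$, and Theorem \ref{thm:c} gives the result.

For $N=1$ we have $c_1(u_{re^{i\varphi}})=\gamma(r)e^{-i\varphi}$. Here $\gamma(r)$ is the mean of $\cos\theta$ for the probability density proportional to $(1-b\cos\theta)^{\al/2-1}$, where $b=2r/(1+r^2)$. Its derivative in $b$ is the covariance of $\cos\theta$ with a strictly increasing function of $\cos\theta$, and so is positive. Moreover $\gamma(0)=0$, and $\gamma(r)\to1$ as $r\to1$ because $2-\al>1$. This proves the case $N=1$.
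\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:b}]
Identify $\cS_k$ with $\cD_k$, which is a continuous family of open discs over $\cD_{k-1}$. By Theorem \ref{thm:a} with $N=k-1$, the subset $\cS_{k-1}$ is a continuous section of this family. Hence $\cM_k$ is homeomorphic to the product of $\cD_{k-1}$ with a punctured disc, that is, to $\T\times\R^{2k-1}$.

If $u_j\to u$ in $\cM_k$, then by \eqref{eq:up} each point of $\Lambda(u)$ is a limit of points of $\Lambda(u_j)$. All these sets have $k$ elements, so $\Lambda(u_j)\to\Lambda(u)$.

Finally, fix distinct points $A_1,\dots,A_k$, and a small closed ball $B\subset\R^k$ centered at $0$. For $\theta\in B$, let $\mu_\theta$ be the uniform probability measure on the points $A_re^{i\theta_r}$. It is the only nonnegative measure with moments $\Phi_k(\mu_\theta)$. Indeed, testing with $\prod_r|x-A_re^{i\theta_r}|^2$ determines the support, and interpolation determines the weights.

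Let $u_{\theta,\va}\in\cS_k$ be the solution whose $c_1,\dots,c_k$ are the moments of $(1-\va)\mu_\theta+\va\ud x$. As $(\theta',\va)\to(\theta,0)$, we have
\[
\frac{u_{\theta',\va}^p\ud x}{\int u_{\theta',\va}^p}\to\mu_\theta\quad\mbox{weakly}.
\]
The corresponding measures for bubbles accumulate only at smooth densities and at single atoms. So $u_{\theta',\va}$ is singular for small $\va$. By the first assertion of Lemma \ref{lem:har}, every atom of $\mu_\theta$ is a limit of singular points.

Since $B$ is compact, for all small $\va$ and all $\theta\in B$ the solution $u_{\theta,\va}$ has exactly $k$ singular points $A_re^{i\Theta_r(\theta)}$. The map $\Theta:B\to\R^k$ is continuous and uniformly close to the identity. Brouwer's theorem, applied to $\theta\mapsto\theta-\Theta(\theta)$, gives a zero of $\Theta$. The corresponding solution has singular set $\{A_1,\dots,A_k\}$.
\end{proof}

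\end{document}
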